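\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Conditions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ev}{\overline{\mathbb{E}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The second derivative of the excursion set density]{On the second derivative of the excursion set density of Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

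\begin{abstract}
The number of excursion set components of a smooth stationary Gaussian field in a large ball is, on average, proportional to the volume. Beliaev, McAuley and Muirhead proved that in the plane the constant of proportionality is an absolutely continuous function of the level. We show that it is twice differentiable, with H\"older continuous second derivative, at every level and in every dimension. The result applies to every $C^4$ field that is isotropic or has a spectral measure which is not purely singular. In particular it covers the random plane wave, including its critical level.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The density of excursion sets}
Let $f:\R^d\to\R$, $d\ge2$, be a smooth stationary Gaussian field with mean zero, variance one and covariance $\kappa(x)=\int e^{i\xi\cdot x}\,d\rho(\xi)$. Write $B(x,R)$ for the open ball of centre $x$ and radius $R$, and $B(R)=B(0,R)$. Let $N_{ES,R}(\ell)$ and $N_{LS,R}(\ell)$ count the components of $\{f\ge\ell\}$ and $\{f=\ell\}$ that lie in $B(R)$. Under mild assumptions the limits
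\[
c_{ES}(\ell)=\lim_{R\to\infty}\frac{\E N_{ES,R}(\ell)}{\mathrm{Vol}\,B(R)},\qquad
c_{LS}(\ell)=\lim_{R\to\infty}\frac{\E N_{LS,R}(\ell)}{\mathrm{Vol}\,B(R)}
\]
exist \cite{NS,KW,BMM1}, and $c_{LS}(0)$ is the Nazarov--Sodin constant. The main theorem of Beliaev, McAuley and Muirhead \cite{BMM1} states that for planar fields
\begin{equation}\label{e:bmm}
c_{ES}(\ell)=\int_\ell^\infty p_{m^+}(t)-p_{s^-}(t)\,dt,
\end{equation}
with a similar formula for $c_{LS}$. Here $p_{m^+}$ and $p_{s^-}$ are the level densities of local maxima and of lower connected saddles. Both functionals are therefore absolutely continuous, and it was asked in \cite{BMM1} whether they are continuously differentiable.

The same authors later proved this \cite{BMM2} for planar fields with correlations decaying like $|x|^{-1-\gamma}$ for some $\gamma>0$, a spectral density bounded below near the origin, and polynomial decay of the one-arm probability at level zero. This class contains the Bargmann--Fock field, $\kappa(x)=e^{-|x|^2/2}$, but not the random plane wave, $\kappa(x)=J_0(|x|)$. They conjectured that for planar fields in the percolation universality class the functionals are analytic away from zero, and twice but not three times differentiable at zero. The conjecture is modelled on the number of clusters per vertex in Bernoulli percolation. Aizenman, Kesten and Newman \cite{AKN} showed that this quantity is $C^1$ in all dimensions, and Kesten \cite{Kes} showed that it is $C^2$ in the plane.

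\subsection{The main results}
We work under the following assumptions.

\begin{condition}\label{c:main}\leavevmode
\begin{enumerate}
\item Almost surely $f\in C^4_{\mathrm{loc}}(\R^d)$.
\item There are $\sigma_0>0$ and a symmetric, compactly supported probability measure $\nu$ with $\rho\ge2\sigma_0^2\nu$, such that the Fourier transform $q$ of $\nu$ lies in $L^p(\R^d)$ for some $p<\infty$, and the support of $\nu$ has positive Lebesgue measure or contains a sphere centred at the origin.
\end{enumerate}
\end{condition}

The second condition holds whenever $\rho$ is not purely singular: take $\nu$ with a bounded density, and $p=2$. It also holds for every non-constant isotropic field: restrict $\rho$ to an annulus, so that $q(x)=O(|x|^{-(d-1)/2})$. It concerns only a part of $\rho$, so $f$ need not be ergodic and $\kappa$ need not decay.

\begin{theorem}\label{t:main}
Let $d\ge2$ and let $f$ satisfy Conditions \ref{c:main}. There exists $\epsilon>0$ such that $c_{ES}$ and $c_{LS}$ belong to $C^{2,\epsilon}_{\mathrm{loc}}(\R)$. That is, they are twice differentiable at every level, and their second derivatives are locally $\epsilon$-H\"older continuous.
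\end{theorem}

\begin{corollary}\label{c:dens}
If $d=2$, the densities $p_{m^\pm}$ and $p_{s^\pm}$ of \cite{BMM1} have versions in $C^{1,\epsilon}_{\mathrm{loc}}(\R)$.
\end{corollary}

This proves the twice differentiability conjectured in \cite{BMM2}, for the random plane wave as well as for the Bargmann--Fock field. It does so in every dimension, without any information on the percolation of $f$.

We describe the idea of the proof. We write $f=f_0+\sigma f_1$ with $\sigma$ small and condition on $f_0$. Apart from local terms, the number of components at levels near $\ell$ is then the number of clusters of a graph whose edges are saddles with Gaussian heights. These saddles are sparse, so their heights are nearly independent. For independent heights, most of the edges that matter in a window of levels of length $s$ come in isolated parallel pairs, and such pairs contribute smoothly. The others have density $O(s^{2+\epsilon})$. The size of the graph is controlled by second differences of $c_{ES}$ itself, so any regularity already known for $c_{ES}$ can be improved by a fixed amount.

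Several ingredients come from earlier work. The use of Morse theory follows \cite{BMM1}, and the monotonicity of a field conditioned on a saddle follows \cite{BMM2}. Our non-degeneracy assumption is adapted from \cite{BMM3}. The estimate for graphs uses the exploration martingale of \cite{AKN} together with a ghost field, as in Hutchcroft's two-ghost inequality \cite{Hut}. The comparison of Gaussian vectors is by Slepian's interpolation.

\subsection{Limits of the result}
The conjecture of \cite{BMM2} predicts that the order two in Theorem~\ref{t:main} cannot be raised to three. We prove neither this nor analyticity away from zero, and our $\epsilon$ is very small. We also assume more smoothness than \cite{BMM1}, and we exclude some purely singular spectral measures allowed there.

Some spectral assumption is necessary, even for ergodic fields. If $\kappa(x)=\cos(x_1)e^{-x_2^2/2}$ then $\rho$ has no atoms and $f(x)=|\zeta(x_2)|\cos(x_1-\arg\zeta(x_2))$ for a stationary complex Gaussian process $\zeta$. For $\ell\le0$ the set $\{f\ge\ell\}$ has no bounded components. For $\ell>0$ it has one per period for each excursion of $|\zeta|$ above $\ell$. Rice's formula gives $c_{ES}(\ell)=(2\pi)^{-3/2}\max(\ell,0)e^{-\ell^2/2}$, which is not differentiable at zero.

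\subsection{Summary of the rest of the paper}
Section \ref{s:main} states the auxiliary results and deduces Theorem \ref{t:main} from them. The estimates on critical points are proved in Section \ref{s:crit}, the reduction to a graph in Section \ref{s:top}, and the estimates on graphs in Section \ref{s:graph}.

\section{Proof of the main results}\label{s:main}

By a \emph{saddle} of a function $F$ we mean a non-degenerate critical point $y$ whose Hessian has exactly one positive eigenvalue. Near $y$ the set $\{F>F(y)\}$ has two components, the \emph{sides} of $y$. The saddle is \emph{merging} if its sides lie in different components of $\{F>F(y)\}$. We write $N(F,t)$ for the number of components of $\{F>t\}$.

\subsection{A gain of regularity}
We say that $c_{ES}$ has \emph{order} $\alpha\in[1,2]$ if, locally uniformly in $\ell$,
\[
|c_{ES}(\ell+a)+c_{ES}(\ell-a)-2c_{ES}(\ell)|\le Ca^\alpha\qquad(0<a\le1).
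\]

\begin{proposition}\label{p:gain}
There are $\epsilon\in(0,1)$ and $k\in\mathbb N$, depending only on $f$, with the following property. Suppose that $c_{ES}$ has order $\alpha$. Let $\psi\in C_c^\infty(-1,1)$ be orthogonal to all polynomials of degree less than $k$, and put $\psi_s(t)=\psi((t-\ell)/s)$. Then, locally uniformly in $\ell$,
\[
\Big|\int\psi_s'(t)\,c_{ES}(t)\,dt\Big|\le Cs^{\alpha+\epsilon}\qquad(0<s\le1).
\]
\end{proposition}

\begin{proof}[Proof (Theorem \ref{t:main})]
Each compact component of a regular level set is the outer boundary of exactly one bounded component of its complement. Hence $c_{LS}(\ell)=c_{ES}(\ell)+c_{ES}(-\ell)$, and it is enough to consider $c_{ES}$.

Choose an even $\phi\in C_c^\infty(-1,1)$ of integral one whose moments of orders $1,\dots,k$ vanish. Put $\beta=2\phi(2\,\cdot)-\phi$ and $c_s=c_{ES}*s^{-1}\beta(\cdot/s)$, so that $c_{ES}=c_{ES}*\phi+\sum_{i\ge0}c_{2^{-i}}$. Each of $\beta,\beta',\beta'',\beta'''$ is the derivative of a function $\psi$ as in Proposition \ref{p:gain}. So if $c_{ES}$ has order $\alpha$, then locally uniformly
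\[
|c_s^{(m)}|\le Cs^{\alpha+\epsilon-m}\qquad(0\le m\le3).
\]
Summing $\min(s^{\alpha+\epsilon},a^2s^{\alpha+\epsilon-2})$ over dyadic $s$ shows that $c_{ES}$ has order $\min(2,\alpha+\epsilon/2)$. By Lemma~\ref{l:basic} below it has order $1$, so after finitely many steps it has order $2$. Then $\sum c''_{2^{-i}}$ converges locally uniformly, and its increments over distance $a$ are at most $C\sum_s\min(s^\epsilon,as^{\epsilon-1})\le Ca^\epsilon$.
\end{proof}

\subsection{Parameters and critical points}
We now fix $\ell$, $\psi$ and a small $s$. Constants may depend on $f$, $\psi$ and a compact interval containing $\ell$. The exponent $\theta\le1/(100d)$ is chosen in Section \ref{s:crit} and depends only on $f$. We set $k=\lceil(d+4)/\theta\rceil$ and
\begin{gather*}
I=[\ell-s,\ell+s],\qquad R=s^{-3},\qquad\Lambda=\log(1/s),\\
\tau=s^{1-\theta},\qquad\sigma=s^{1-4\theta},\qquad\delta=4\sigma\Lambda,\qquad r=s^{20\theta}.
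\end{gather*}
We write $X\lesssim Y$ for $X\le C\Lambda^CY$, and $\Ev=R^{-d}\E$. A random variable $X$ is \emph{negligible} if $\Ev|X|\lesssim s^{2+\theta}$.

Write $f=f_0+\sigma f_1$, where $f_0$ and $f_1$ are independent with spectral measures $\rho-\sigma^2\nu$ and $\nu$. Let $\cG$ be the event that $f$, $f_0$ and $f_1$ have $C^2$ norm at most $\Lambda$ on $D=B(R+1)$. By the Borell--TIS inequality, $\P(\cG^c)$ decays faster than any power of $s$.

To avoid boundary critical points, let $\Theta=0$ on $B(R)$ and $\Theta(x)=t^5/(1-t)$ for $|x|=R+t$, $0\le t<1$. \emph{From now on $f$ and $f_0$ denote the functions $f-\Theta$ and $f_0-\Theta$ on $D$.} Their excursion sets are relatively compact, and almost surely they are Morse with distinct critical values (Lemma \ref{l:nondeg}). Thus
\begin{equation}\label{e:morse}
N(f,t)=\#\{\text{local maxima above }t\}-\#\{\text{merging saddles above }t\}.
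\end{equation}

\begin{lemma}\label{l:basic}
Let $F\in\{f,f_0\}$.
\begin{enumerate}
\item The function $c_{ES}$ is Lipschitz, and $\E N(f,t)=c_{ES}(t)\mathrm{Vol}\,B(R)+O(R^{d-1})$ uniformly in $t$.
\item The number of critical points of $F$ outside $B(R-6)$ has mean $O(R^{d-1})$. The number with values in $[\ell-1,\ell+1]$, multiplied by $\id_{\cG^c}$, is negligible.
\item For $h\le3$ and a Borel set $A\subset\R^2$, the expected number of pairs of distinct saddles $y,y'\in B(R)$ of $F$ with $|y-y'|\le h$ and $(F(y),F(y'))\in A$ is at most $CR^dh\,\mathrm{Area}(A)$.
\end{enumerate}
\end{lemma}

Let $q_x=q(\cdot-x)$ and $Q=-\nabla^2q(0)$. By Lemma \ref{l:nondeg}, $Q$ is positive definite and $|q|<1$ away from the origin. Since $q$ is band-limited and in $L^p$, it tends to zero at infinity with all its derivatives. Hence
\begin{equation}\label{e:q}
1-|q(x)|\ge c\min(|x|^2,1).
\end{equation}
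For $x\in B(R)$ and $u\in\R$ define
\[
f^{x,u}=f+(u-f(x))q_x+\nabla f(x)\cdot Q^{-1}\nabla q_x .
\]
This function has a critical point at $x$ with value $u$ and Hessian $\nabla^2f^{x,0}(x)-uQ$. Let $\lambda_1\ge\lambda_2$ be the two largest eigenvalues of $Q^{-1}\nabla^2f^{x,0}(x)$. Then $x$ is a local maximum for $u>\lambda_1$ and a saddle for $\lambda_2<u<\lambda_1$. In the second case its sides contain the two directions of the top eigenvector. The set $\{f^{x,u}>u\}=\{f^{x,0}>u(1-q_x)\}$ decreases with $u$. So there is a \emph{threshold} $T_x\in[\lambda_2,\lambda_1]$ such that $x$ is merging for $T_x<u<\lambda_1$ and is not merging for $\lambda_2<u<T_x$.

Given $f_0$, the function $f^{x,u}$ is $f$ conditioned on $f(x)=u$, $\nabla f(x)=0$. The Kac--Rice formula \cite[Chapter 6]{AW}, extended to measurable weights $\Xi\ge0$ by the monotone class theorem, gives
\begin{equation}\label{e:KR}
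\E\sum_{y\in B(R):\,\nabla f(y)=0}\Xi(y,f,f_0)=\int_{B(R)}\E\int_\R W_x(u)\,\Xi(x,f^{x,u},f_0)\,du\,dx .
\end{equation}
Here $W_x(u)=\gamma(u-f_0(x),-\nabla f_0(x))\,|\det\nabla^2f^{x,u}(x)|$, and $\gamma$ is the density of $\sigma(f_1(0),\nabla f_1(0))$.

We shall discard two kinds of critical points. A critical point $y\in B(R)$ of $f$ with $f(y)\in I$ is \emph{flat} if $\det\nabla^2f^{y,u}(y)/\det\nabla^2f(y)\notin[1/2,2]$ for some $u\in I$. This is the case if $\lambda_1$ or $\lambda_2$ lies in $I$. Next, for $F\in\{f,f_0\}$, a point is \emph{near-critical} if $|F-\ell|\le6\delta$ and $|\nabla F|\le2\delta^{2/3}$ there. Let $E_r=\{|q|>r\}\cup B(3)$. A saddle $y$ of $F$ with $|F(y)-\ell|\le5\delta$ is \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(B1)] $y\notin B(R-6)$;
\item[(B2)] another saddle of $F$ with value within $5\delta$ of $\ell$ lies within distance $50r$ of $y$;
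\item[(B3)] there are near-critical points $x',x''\in(y+E_r)\cap B(R-1)$ such that $y,x',x''$ are at mutual distances at least $r$.
\end{enumerate}
Let $b$ be the total number of bad saddles of $f$ and $f_0$.

\begin{lemma}\label{l:rare}
The following are negligible:
\begin{enumerate}
\item the number $b$;
\item the number of flat critical points;
\item the number of non-flat saddles $y\in B(R)$ of $f$ with $f(y),T_y\in I$ such that $f^{y,T_y}$ has another saddle in $B(R)$ at level $T_y$ within distance $50r$ of $y$.
\end{enumerate}
\end{lemma}

Put $K=1+2/\inf_{|x|\ge1}(1-q(x))$. A saddle $y$ of $f$ is \emph{$a$-exceptional} if it is bad, or if $y\in B(R-6)$, $|f(y)-\ell|\le a$ and one of the following holds: $|T_y-\ell|\le Ka$; or $B(y,3)$ contains another saddle of $f$ with value within $a$ of $\ell$. The next lemma is the only place where the order of $c_{ES}$ is used.

\begin{lemma}\label{l:exc}
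If $c_{ES}$ has order $\alpha$ and $s\le a\le2\delta$, then $\Ev\#\{a\text{-exceptional saddles}\}\le Ca^\alpha$.
\end{lemma}

\subsection{Graphs with labels}
Graphs are finite and may have loops and multiple edges. Two edges are in the same \emph{block} if they are equal or lie on a common cycle. The rank of a set of edges is the size of a largest forest that it contains. Let the edges of $H$ carry real labels $U_e$. An edge is \emph{open at level $t$} if $U_e>t$. Let $t_e\in[-\infty,\infty]$ be the supremum of the levels at which the ends of $e$ are joined by open edges other than $e$. Define
\[
\cR(H,U)=\int\psi_s'(t)\operatorname{rank}\{e:U_e>t\}\,dt=\sum_e\psi_s(U_e)\id_{U_e>t_e},
\]
where the second equality holds when the labels in $I$ are distinct. For an interval $J=[u,u']$, the minor $H_J$ is obtained by contracting the edges with $U_e>u'$ and deleting those with $U_e\le u$. We use three immediate facts.
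\begin{enumerate}
\item[(G1)] Deleting an edge changes $\cR$ by at most $\int|\psi'|$.
\item[(G2)] $\cR$ is additive over blocks, and $\cR(H,U)=\cR(H_J,U)$ if $J\supset I$.
\item[(G3)] $\cR$ is Lipschitz in $U$, with $\partial_e\cR=\psi_s'(U_e)\id_{U_e>t_e}$.
\end{enumerate}

The main topological lemma is as follows.

\begin{lemma}\label{l:top}
The function $f_0$ determines an open set $\cI\subset B(R)$, a graph $H$ with at most $CR^dr^{-d}$ edges, and distinct saddles $x_j$ of $f_0$ indexed by the edges of $H$. The $x_j$ are not bad and have values within $\delta$ of $\ell$. Almost surely on $\cG$ the following hold.
\begin{enumerate}
\item Every non-flat saddle $y\in\cI$ of $f$ with $f(y),T_y\in I$ is counted in Lemma \ref{l:rare}(3).
\item There are distinct saddles $y_j$ of $f$ with $|y_j-x_j|\le50r$, whose values $U_j=f(y_j)$ satisfy $U_j=f_0(x_j)+\sigma f_1(x_j)+O(\delta r)$ and
\[
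\sum_{y\notin\cI\ \mathrm{merging}}\psi_s(f(y))=\cR(H,U)+O(b).
\]
\item Every $y_j$ is $2\delta$-exceptional.
\item One can add at most $b$ labelled edges to $(H,U)$ so that the resulting graph $H^+$ has the following property. If $a\le\delta/2$ and $j$ is an edge of $H^+_{[\ell-a,\ell+a]}$ belonging to $H$ which is neither a loop nor a bridge, then $y_j$ is $a$-exceptional.
\end{enumerate}
\end{lemma}

We also need two results on Gaussian labels. In both, $H$ is an arbitrary graph with $n$ edges.

\begin{lemma}\label{l:decouple}
Let $U,\tilde U$ be Gaussian labels with equal means and covariances $\sigma^2\Gamma,\sigma^2\tilde\Gamma$, where $\Gamma$ and $\tilde\Gamma$ have unit diagonals. Suppose that for all $e,e'$ the entries $\Gamma_{ee'}$ and $\tilde\Gamma_{ee'}$ are either equal or both at most $\eta\le1/2$ in absolute value. Then $|\E\cR(H,U)-\E\cR(H,\tilde U)|\le Cn\eta\sigma/s$.
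\end{lemma}

\begin{lemma}\label{l:indep}
There is an absolute constant $\epsilon_0\in(0,1)$ with the following property. If the labels are independent Gaussian variables with variances in $[\tau^2/2,\tau^2]$ and means within $4\tau\Lambda$ of $\ell$, then $|\E\cR(H,U)|\lesssim n(s/\tau)^{2+\epsilon_0}$.
\end{lemma}

\subsection{Proof of the gain of regularity}

\begin{proof}[Proof (Proposition \ref{p:gain})]
By \eqref{e:morse} and Lemma \ref{l:basic},
\[
\mathrm{Vol}\,B(1)\int\psi_s'c_{ES}=\Ev\sum_{y\in B(R)\ \mathrm{maximum}}\psi_s(f(y))-\Ev\sum_{y\ \mathrm{merging}}\psi_s(f(y))+O(s^3).
\]

\emph{Step 1: maxima, and saddles in $\cI$.} By \eqref{e:KR}, these two contributions are obtained by integrating over $x$ the expectations of
\[
\int\psi_s(u)W_x(u)\id_{u>\lambda_1}\,du\qquad\text{and}\qquad\id_{x\in\cI}\int\psi_s(u)W_x(u)\id_{T_x<u<\lambda_1}\,du .
\]
Suppose that the indicator in one of these integrals is constant on $I$. Then $\psi_s$ is integrated against zero, or against a Gaussian density of width $\sigma$ times a polynomial. By Taylor's formula and the vanishing moments of $\psi$, the integral is at most
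\[
C\sigma^{-d-1}(s/\sigma)^k\big(1+\|\nabla^2f^{x,\ell}(x)\|\big)^d,
\]
which has expectation $O(s^3)$. Otherwise $\lambda_1\in I$ or, for the second integral, $T_x\in I$. Reading \eqref{e:KR} backwards, we bound this part by a constant times the expected number of flat points and of non-flat saddles $y\in\cI$ with $f(y),T_y\in I$. These numbers are negligible by Lemmas \ref{l:basic}(2), \ref{l:rare} and \ref{l:top}(1). Both contributions are therefore $\lesssim s^{2+\theta}$.

By Lemma \ref{l:top}(2), it remains to bound $\Ev[\cR(H,U)\id_\cG]$. Since $|\cR(H,\cdot)|\le CR^dr^{-d}$, we may ignore events whose probability decays faster than any power of $s$, and we do so below. By Lemmas \ref{l:exc} and \ref{l:top}(3), the number $n$ of edges of $H$ satisfies $\Ev n\lesssim\sigma^\alpha$.

\emph{Step 2: introducing independent noise.} Condition on $f_0$. Put $m_j=f_0(x_j)$ and $\xi_j=f_1(x_j)$, so that $\xi$ has covariance $\Gamma_{ij}=q(x_i-x_j)$. Call $i\ne j$ a \emph{pair} if $|\Gamma_{ij}|>r$. No $x_j$ satisfies (B2) or (B3), so each edge belongs to at most one pair. Let $\Gamma^0$ be obtained from $\Gamma$ by setting to zero the off-diagonal entries that do not correspond to pairs. It is block diagonal with blocks of size at most two, and positive definite by \eqref{e:q}. Using functional calculus, define
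\[
A=\big(1-\tau^2\sigma^{-2}(\Gamma^0)^{-1}\big)_+^{1/2},\qquad\tilde U=m+\sigma A\xi+\zeta,
\]
where $\zeta$ is a centred Gaussian vector, independent of $f_1$, with covariance
\[
\sigma^2(\Gamma^0-A\Gamma^0A)=\min(\sigma^2\Gamma^0,\tau^2).
\]
The covariance of $\tilde U$ is $\sigma^2(\Gamma^0+A(\Gamma-\Gamma^0)A)$. It agrees with $\sigma^2\Gamma$ on the diagonal blocks, and its other entries are at most $2r\sigma^2$ in absolute value. By (G3) and Lemma \ref{l:decouple}, replacing $U$ first by $m+\sigma\xi$ and then by $\tilde U$ changes $\Ev\cR$ by
\begin{equation}\label{e:err1}
\lesssim\sigma^\alpha\,r\sigma/s\le s^{\alpha+8\theta}.
\end{equation}

\emph{Step 3: passing to a smaller window.} Since $(1-A)^2\le1-A^2$, each coordinate of $\sigma(1-A)\xi$ has variance at most $\tau^2$. Also $\delta r\le\tau$. So we may assume that $|U_j-m_j-\sigma(A\xi)_j|\le\tau\Lambda$ and $|\zeta_j|\le\tau\Lambda$ for all $j$.

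Condition on $f_0$ and $f_1$. The $\zeta_j$ have variances in $[\tau^2/2,\tau^2]$. They are independent, except within pairs with $1-|\Gamma_{ij}|<\tau^2/\sigma^2$. We call such pairs \emph{tight}. By \eqref{e:q} they satisfy $|y_i-y_j|\le C\tau/\sigma$.

Let $a=3\tau\Lambda$ and $J=[\ell-a,\ell+a]$, and form the minor $H_J^+$ using the labels $U$. If $U_j$ lies above or below $J$, then $\tilde U_j$ lies on the same side of $I$. By (G1) and (G2), therefore, $\cR(H,\tilde U)=\cR(H_J^+,\tilde U)+O(b)$, where the added edges keep their labels. Loops of $H_J^+$ contribute nothing. A bridge $j$ belonging to $H$ contributes $\psi_s(\tilde U_j)$, whose conditional mean is $O((s/\tau)^k)$. The sum of these means is negligible by the choice of $k$.

Let $H'$ be obtained from $H_J^+$ by deleting the loops, the bridges, the added edges, and all tight pairs with $U_i,U_j\in J$. By Lemma \ref{l:basic}(3) the number of such pairs is negligible, because $\tau^2\cdot\tau/\sigma=s^{2+\theta}$. By (G1) their deletion costs a negligible amount.

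The graph $H'$ is determined by $f_0$ and $f_1$, and its labels $\tilde U$ satisfy the hypotheses of Lemma~\ref{l:indep}. By Lemmas \ref{l:exc} and \ref{l:top}(4), its number of edges $n'$ satisfies $\Ev n'\lesssim\tau^\alpha$. Hence
\[
|\Ev\cR(H,\tilde U)|\lesssim\tau^\alpha(s/\tau)^{2+\epsilon_0}+s^{2+\theta}\lesssim s^{\alpha+\theta\epsilon_0}.
\]
Together with Step 1 and \eqref{e:err1}, this proves the proposition with $\epsilon=\theta\epsilon_0/2$.
\end{proof}

\begin{proof}[Proof (Corollary \ref{c:dens})]
By Lemma \ref{l:nondeg} the field satisfies the conditions of \cite{BMM1}. Step 1 gives $|\int\psi_sp_{m^+}|\lesssim s^{2+\theta}$. The proof of Theorem \ref{t:main}, applied to a primitive of $p_{m^+}$, then shows that $p_{m^+}\in C^{1,\epsilon}_{\mathrm{loc}}$. By \eqref{e:bmm}, $p_{s^-}=p_{m^+}+c_{ES}'$ almost everywhere. The other two densities are reflections of these.
\end{proof}

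\section{Critical point densities}\label{s:crit}

The spectral measures of $f$ and $f_0$ dominate $\sigma_0^2\nu$. Lower bounds on covariance matrices for $f_1$ therefore pass to $f$ and $f_0$, uniformly in $\sigma\le\sigma_0$. The local $C^4$ norms of the underlying stationary fields have uniformly Gaussian tails.

\begin{lemma}\label{l:nondeg}
Let $x_i$ be distinct points and $P_i$ polynomials. If $\sum_iP_i(\xi)e^{i\xi\cdot x_i}$ vanishes on the support of $\nu$, then every $P_i$ is divisible by $|\xi|^2-a^2$ for some $a>0$. Consequently:
\begin{enumerate}
\item the vectors $(f_1(x_i),\nabla f_1(x_i))$ are jointly non-degenerate, and $\nabla^2f_1(0)$ is non-degenerate;
\item for a unit vector $e$, with $\nabla_\perp$ the gradient orthogonal to $e$, the vector
\[
(f_1,\partial_ef_1,\partial_e^2f_1,\partial_e^3f_1,\nabla_\perp f_1,\partial_e\nabla_\perp f_1)(0)
\]
is non-degenerate;
\item given $f_1(0)$ and $\nabla f_1(0)$, the law of $\nabla^2f_1(0)$ is supported on an affine space parallel to a subspace that contains all traceless symmetric matrices;
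\item almost surely $f$ and $f_0$ are Morse with distinct critical values, and for every critical point $y\in B(R)$ of $f$ and every $u$, the critical points of $f^{y,u}$ at level $u$ other than $y$ are non-degenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
If the support has positive measure, the sum vanishes identically and all the $P_i$ are zero. Otherwise it vanishes on a sphere of radius $a$. Parametrise a generic great circle by $|z|=1$. The sum becomes $\sum_iL_i(z)\exp(\alpha_iz-\bar\alpha_i/z)$, with Laurent polynomials $L_i$ and distinct $\alpha_i$. It vanishes for all $z\ne0$, and letting $z\to\infty$ along a generic ray shows that all the $L_i$ vanish. So each $P_i$ vanishes on the sphere, which proves the first assertion.

A non-zero multiple of $|\xi|^2-a^2$ is not homogeneous and has degree at least two in every variable. This gives (1) and (2). If its degree is two then its quadratic part is a multiple of $|\xi|^2$, which gives (3).

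The first part of (4) follows from (1) and Bulinskaya's lemma \cite[Propositions 6.5 and 6.11]{AW}. For fixed $x$, the same results show that $f^{x,0}/(1-q_x)$ is almost surely Morse on $D\setminus\{x\}$. Its critical points at level $u$ are those of $f^{x,u}$, with proportional Hessians. Now apply \eqref{e:KR}.
\end{proof}

\begin{proof}[Proof (Lemma \ref{l:basic})]
We have $\|\nabla^2\Theta\|\le C(1+|\nabla\Theta|^2)$, while the Kac--Rice intensity of critical points contains the factor $e^{-c|\nabla\Theta|^2}$. So this intensity is bounded on $D$, which gives the first part of (2). Conditioning on $F(x)\in[\ell-1,\ell+1]$ and $\nabla F(x)=0$ adds bounded means to the fields and reduces their covariances. The second part of (2) thus follows from the Kac--Rice formula and the Borell--TIS inequality.

The number of excursion components meeting $\partial B(R)$ is at most the number of critical points of $f|_{\partial B(R)}$, which has mean $O(R^{d-1})$. The integral-geometric sandwich \cite[Lemma 1]{NS} then shows that $c_{ES}$ exists and that $\E N_{ES,R}(t)=c_{ES}(t)\mathrm{Vol}\,B(R)+O(R^{d-1})$. Every component of $\{f>t\}$ not contained in $B(R)$ meets $\partial B(R)$ or has a local maximum outside $B(R)$. This gives the formula in (1). Critical values in $B(R)$ have a bounded density, so $c_{ES}$ is Lipschitz by \eqref{e:morse}.

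For (3), let $x'=x+he$ with $|e|=1$ and $h\le3$. Let $Y$ consist of the divided differences of $t\mapsto F(x+te)$ at the nodes $(0)$, $(0,0)$, $(0,0,h)$, $(0,0,h,h)$, together with $\nabla_\perp F(x)$ and $h^{-1}(\nabla_\perp F(x')-\nabla_\perp F(x))$. By Lemma \ref{l:nondeg}(1),(2) and compactness, $Y$ is non-degenerate uniformly in $h$ and $e$. It is a linear image of the values and gradients at $x$ and $x'$, with Jacobian $h^{-d-3}$.

Suppose that both gradients vanish, and let $M$ be the $C^4$ norm of $F$ on the segment $[x,x']$. Then $\int_0^h\nabla^2F(x+te)e\,dt=0$. Hence $\nabla^2F(x)e=O(Mh)$ and, by the trapezoid rule, $\nabla^2F(x)e+\nabla^2F(x')e=O(Mh^2)$. The other columns of the two Hessians differ by $O(Mh)$, so
\[
\det\nabla^2F(x)+\det\nabla^2F(x')=O(M^dh^2).
\]
If both points are saddles, the determinants have the same sign, so each is $O(M^dh^2)$. The conditional moments of $M$ grow polynomially in $Y$, whose density has Gaussian decay. The two-point Kac--Rice intensity of saddles with given values is therefore at most $Ch^{-d-3}h^4=Ch^{1-d}$. Integrating over $x$, $x'$ and $A$ proves (3).
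\end{proof}

\begin{proof}[Proof (Lemma \ref{l:rare})]
\textbf{(1)} Lemma \ref{l:basic} deals with (B1), and with (B2) because $\delta^2r\lesssim s^{2+12\theta}$.

For (B3), we claim that the values and gradients of $F$ at three points at mutual distances at least $r/2$ have a joint density bounded by $Cr^{-\mu}$, where $\mu$ depends only on $\nu$. It suffices to bound from below the determinant of the covariance matrix for $f_1$. This determinant is real-analytic and vanishes only when two points coincide. On configurations of bounded diameter the claim therefore follows from the \L{}ojasiewicz inequality.

If the diameter is large, one point is far from the other two. Represent the data at those two by $Y$ if they are within distance $3$, and leave the data unchanged otherwise. The resulting vector is uniformly non-degenerate, and its covariance with the data at the far point tends to zero. This proves the claim.

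Since $q$ is Lipschitz and in $L^p$, the unit neighbourhood of $E_r$ has volume at most $Cr^{-p-d}$. On $\cG$, a point of the grid $\delta^{2/3}\mathbb Z^d$ nearest to a near-critical point has $|F-\ell|\le7\delta$ and $|\nabla F|\le C\Lambda\delta^{2/3}$. Apply the Kac--Rice formula for $y$ and a union bound over two grid points. The expected number of saddles satisfying (B3) on $\cG$, per unit volume, is then
\[
\lesssim\delta\,r^{-\mu}\big(r^{-p-d}\delta^{-2d/3}\cdot\delta\cdot\delta^{2d/3}\big)^2=\delta^3r^{-\mu-2p-2d}.
\]
We choose $\theta$ so small that this is at most $s^{5/2}$.

In the rest of this section we use \eqref{e:KR} with $\sigma_0$ in place of $\sigma$, so that $\gamma$ is a fixed density. This is allowed because the quantities to be estimated depend only on $f$.

\textbf{(2)} On $\cG$, a flat point has $|\det\nabla^2f|\le\eta:=Cs\Lambda^{d-1}$. Fix an invertible traceless symmetric matrix $A_0$. By Lemma \ref{l:nondeg}(3), given $f_0$, the matrix $\nabla^2f^{x,u}(x)$ is the sum of $\zeta A_0$ and an independent matrix, where $\zeta$ is Gaussian with a fixed positive variance. Its determinant is a polynomial in $\zeta$ with leading coefficient $\det A_0$. So it has modulus at most $\eta$ with probability $O(\eta^{1/d})$. By \eqref{e:KR}, the expected number of such points per unit volume is $O(s\eta^{1+1/d})\lesssim s^{2+1/d}$.

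\textbf{(3)} Let $\mathcal L_x$ be the event that $T_x\in I\cap(\lambda_2,\lambda_1)$ and that $f^{x,T_x}$ has a second saddle as in the statement. For $u,u'\in I$ and all $z,v$ we have $\gamma(u-z,v)\le2\gamma(u'-z,v)+s^3$. By \eqref{e:KR} and non-flatness, the expected number in question is at most
\[
Cs\int_{B(R)}\E[W_x(T_x);\mathcal L_x]\,dx+Cs^4R^d.
\]
On $\mathcal L_x$, the second saddle persists in $f^{x,u}$ for $u$ close to $T_x$, and its value is within $3|u-T_x|$ of $u$. Hence
\[
W_x(T_x)\id_{\mathcal L_x}\le\liminf_{\eta\to0}\frac1{2\eta}\int_{\ell-2s}^{\ell+2s}W_x(u)\id_{\mathcal L_{x,u,\eta}}\,du .
\]
Here $\mathcal L_{x,u,\eta}$ is the event that $f^{x,u}$ has a saddle at $x$ and another in $B(R)\cap B(x,51r)$ with value within $3\eta$ of $u$. By Fatou's lemma, \eqref{e:KR} and Lemma \ref{l:basic}(3), $\int\E[W_x(T_x);\mathcal L_x]\,dx\le CR^dsr$. The total is $O(s^2rR^d)$.
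\end{proof}

\begin{proof}[Proof (Lemma \ref{l:exc})]
By Lemmas \ref{l:basic}(3) and \ref{l:rare}(1), it suffices to count the saddles with $f(y)$ and $T_y$ in $J=[\ell-a',\ell+a']$, where $a'=Ka$. The functions $W_x(u)\id_{u>\lambda_1}$ and $W^s_x(u)=W_x(u)\id_{\lambda_2<u<\lambda_1}$ are Lipschitz in $u$ near $\ell$, because $W_x$ vanishes at $\lambda_1$ and $\lambda_2$. Their Lipschitz constants have bounded expectation.

Let $\omega(t)=(2-|t-\ell|/a')_+$. By \eqref{e:morse}, the second difference of $N(f,\cdot)$ at $\ell$ with step $2a'$ equals $a'$ times the sum of $\omega'(f(y))$ over maxima, minus the same over merging saddles. Apply \eqref{e:KR} and integrate by parts in $u$. The only boundary term is at $u=T_x$. With Lemma \ref{l:basic} we obtain
\[
R^{-d}\int_{B(R)}\E[\omega(T_x)W_x^s(T_x)]\,dx\le C\big(a^{\alpha-1}+a+(aR)^{-1}\big)\le Ca^{\alpha-1}.
\]
Since $\omega\ge1$ on $J$, the expected number of saddles in question, per unit volume, is
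\[
R^{-d}\int_{B(R)}\E\Big[\id_{T_x\in J}\int_JW^s_x(u)\,du\Big]dx\le Ca\cdot a^{\alpha-1}+Ca^2\le Ca^\alpha.\qedhere
\]
\end{proof}

\section{Topological lemmas}\label{s:top}

In this section we prove Lemma \ref{l:top}. We use the following standard consequence of the Morse lemma and the implicit function theorem.
\begin{enumerate}
\item[(M)] Let $F$ and $h\ge0$ be $C^2$, with $\{F\ge t-1\}$ compact, and suppose that the critical points of $F$ at level $t$ in the support of $h$ are non-degenerate. For all small $\eta>0$, two components of $\{F>t\}$ are connected in $\{F+\eta h>t\}$ if and only if they are linked by a chain of saddles at level $t$ at which $h>0$.
\end{enumerate}
In particular, a saddle at level $t$ is merging if and only if adding a small bump around it lowers $N(F,t)$.

\subsection{Sites}
Define
\begin{gather*}
V=\{f_0>\ell+4\delta\},\qquad Z=\{|f_0-\ell|<5\delta,\ |\nabla f_0|<\delta^{2/3}\},\\
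\mathcal W=\{w\in C^2(D):|w|\le4\delta,\ |\nabla w|\le\delta^{2/3}/4\}.
\end{gather*}
For $w\in\mathcal W$, all critical points of $f_0+w$ at level $\ell$ lie in $Z$.

Let $\chi$ be smooth and increasing, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Let $\Phi_t$ be the flow of $\chi(\delta^{-2/3}|\nabla f_0|)\nabla f_0/|\nabla f_0|^2$, and put $S=\bigcup_{0\le t\le10\delta}\Phi_t(Z)$. This open set lies within distance $20\delta^{1/3}\le r/4$ of $Z$. Let $O_j$ be the components of the open $r$-neighbourhood of $Z$. There are at most $CR^dr^{-d}$ of them. The sets $S_j=S\cap O_j$ are the \emph{sites}. Choose cut-offs $\chi_j$ supported in $O_j$, equal to $1$ on $S_j$, with $|\nabla\chi_j|\le C/r$. Since $\delta/r\ll\delta^{2/3}$, the perturbations built from them below belong to $\mathcal W$.

For $w\in\mathcal W$, consider the set $V\cup(S_j\cap\{f_0+w>\ell\})$. Let $\cP_j(w)$ be the partition that it induces on the components of $V$, and let $n_j(w)$ be the number of its components that miss $V$. Both depend only on $w|_{S_j}$, and $\cP_j(w)$ becomes coarser as $w$ increases. We write $\vee$ for the join of partitions and $|\cP|$ for the number of classes.

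\begin{lemma}\label{l:join}
For $w\in\mathcal W$, the partition that $X=\{f_0+w>\ell\}$ induces on the components of $V$ is $\bigvee_j\cP_j(w)$, and
\[
N(f_0+w,\ell)=\sum_jn_j(w)+\Big|\bigvee_j\cP_j(w)\Big| .
\]
\end{lemma}

\begin{proof}
Both $f_0$ and $f_0+w$ are non-decreasing along the flow. On $\{|f_0-\ell|<5\delta\}\setminus Z$ the function $f_0$ increases at unit speed. So an orbit starting in $\{f_0>\ell-5\delta\}$ that avoids $Z$ for time $10\delta$ enters $V$. It follows that $X'=V\cup(S\cap X)$ is forward invariant and that $\Phi_{10\delta}(X)\subset X'$. The inclusion $X'\subset X$ is therefore a homotopy equivalence. Since $V$ is open and the $S_j$ are open and disjoint, the components of $X'$ are as stated.
\end{proof}

On $\cG$ we have $\|f-f_0\|_{C^1}\le\delta/4$. Write $\cP_j(F,t)=\cP_j(F-f_0+\ell-t)$, for $F=f_0$ and $|t-\ell|\le4\delta$, or for $F=f$ and $|t-\ell|\le3\delta$.

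\begin{lemma}\label{l:local}
As $t$ decreases, $\cP_j(F,t)$ changes only when $t$ passes the value of a saddle $y\in S_j$ of $F$. It then changes by uniting the two classes to which the sides of $y$ are connected.
\end{lemma}

\begin{proof}
Let $w=\chi_j(F-f_0+\ell-t)-4\delta(1-\chi_j)$. Then $\cP_i(w)$ is the partition into singletons for $i\ne j$, and decreasing $t$ adds a multiple of $\chi_j$ to $w$. The critical points of $f_0+w$ at level $\ell$ in the support of $\chi_j$ lie in $S_j$, where $f_0+w-\ell=F-t$. There is at most one of them. Now apply (M) and Lemma~\ref{l:join}.
\end{proof}

Let $\mu_j$ be the number of components of $V$ minus $|\cP_j(4\delta)|$. By Lemma \ref{l:local}, $\mu_j$ is at most the number of saddles of $f_0$ in $S_j$ with values within $4\delta$ of $\ell$.

Call the site $j$ \emph{large} if $O_j$ has diameter greater than $50r$. In that case, near any given point of $O_j$, there are three points of $Z$ within distance $21r$ of it and at mutual distances at least $8r$. Two of these are at distance at least $r$ from any given $y$. By (B1) and (B3) we conclude:
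\begin{equation}\label{e:large}
\parbox{0.85\textwidth}{a saddle of $f_0$, or on $\cG$ of $f$, with value within $5\delta$ of $\ell$ is bad if $B(y,2)$ meets a large site, where $y$ is its position.}
\end{equation}

Call a site \emph{bad} if it is large, or $O_j\not\subset B(R-5)$, or it contains a bad saddle of $f_0$. Every saddle of $f_0$ in a bad site with value within $5\delta$ of $\ell$ is bad, so $\sum_{j\text{ bad}}\mu_j\le b$. Moreover, on $\cG$ the bad sites contain at most $b$ saddles of $f$ with values in $I$. Indeed, in sites of the first two kinds all of these saddles are bad. A site of the third kind only contains a bad saddle of $f_0$ and, by (B2), at most one such saddle of $f$ that is not bad.

A site that is not bad has $\mu_j\le1$. If $\mu_j=1$, it can unite only two fixed components of $V$, its \emph{ends}. Call such a site \emph{active} if $\cP_j(-\delta)\ne\cP_j(\delta)$ and its ends are joined by $\bigvee_{i\ne j}\cP_i(\delta)$ but not by $\bigvee_{i\ne j}\cP_i(-\delta)$. A site that is neither bad nor active is \emph{inert}.

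Let $\cI$ be the union of the inert sites. The vertices of $H$ are the classes of $\bigvee_i\cP_i(-\delta)$, and its edges are the active sites, each joining its ends. For active $j$, let $x_j$ be the saddle of $f_0$ at which $\cP_j(f_0,t)$ changes. It is not bad, and $|f_0(x_j)-\ell|\le\delta$. All of this is determined by $f_0$.

\subsection{The four properties}
We now work on $\cG$.

\begin{proof}[Proof (Lemma \ref{l:top}(1))]
Let $j$ be inert and $|w|\le\delta$. Then $\cP_j(w)$ does not depend on $w$, or the ends of $j$ are never joined by the other sites, or they always are. In each case Lemma \ref{l:join} expresses $N(f_0+w,\ell)$ as a function of $w|_{S_j}$ plus a function of $w$ on the other sites. So, for $\sup|w|<\delta$, whether a saddle in $S_j$ at level $\ell$ is merging depends only on $w|_{S_j}$.

Let $y\in S_j$ be as in the statement, $T=T_y$ and $F=f^{y,T}$. As $y$ is not flat, $\lambda_2<T<\lambda_1$. We have
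\[
f^{y,T-\eta}-(T-\eta)=F-T+\eta(1-q_y),
\]
and $y$ is merging for small $\eta<0$ but not for small $\eta>0$. Since $\{F>T\}$ is open, $y$ is merging for $F$. By the previous paragraph, $y$ is not merging for $F+\eta\chi_j(1-q_y)$ when $\eta>0$ is small. By (M) and Lemma \ref{l:nondeg}(4), $F$ has a saddle at level $T$ at which $\chi_j(1-q_y)>0$. This saddle lies in $O_j\setminus\{y\}$, and so within distance $50r$ of $y$.
\end{proof}

\begin{proof}[Proof (Lemma \ref{l:top}(2))]
Let $j$ be active. On $S_j$ we have $f=f_0+\sigma f_1(x_j)+O(\delta r)$. By monotonicity, $\cP_j(f,t)$ changes at a level $U_j=f_0(x_j)+\sigma f_1(x_j)+O(\delta r)$. By Lemma \ref{l:local}, $U_j$ is the value of a saddle $y_j\in S_j$ of $f$ whose sides are connected to the two ends of $j$. By Lemma~\ref{l:join}, $y_j$ is merging if and only if these ends are not joined by $\bigvee_{i\ne j}\cP_i(f,U_j)$.

For each bad site $i$, add to $H$ at most $\mu_i$ labelled edges, chosen so that for $|t-\ell|\le\delta/2$ those with labels above $t$ generate $\cP_i(f,t)$. This defines $H^+$. For such $t$, the ends of an active site $j$ are joined by $\bigvee_{i\ne j}\cP_i(f,t)$ if and only if they are joined in $H^+$ by edges other than $j$ that are open at level $t$. Indeed, an inert site is never open, or has its ends in the same vertex of $H$, or lies on no cycle. By (G1),
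\[
\sum_j\psi_s(U_j)\id_{y_j\text{ merging}}=\cR(H^+,U)+O(b)=\cR(H,U)+O(b).
\]
Any other saddle of $f$ outside $\cI$ with value in $I$ lies in a bad site, or shares an active site with some $y_j$ and so satisfies (B2). There are $O(b)$ of these.
\end{proof}

\begin{proof}[Proof (Lemma \ref{l:top}(3) and (4))]
In both cases we have an active site $j$ and $a\le2\delta$ such that $|U_j-\ell|\le a$, and the ends of $j$ are joined by $\bigvee_{i\ne j}\cP_i(f,\ell-a)$ but not by $\bigvee_{i\ne j}\cP_i(f,\ell+a)$. For (3) this follows from the definition of an active site, with $a=2\delta$. For (4) it follows from the previous proof.

Write $y=y_j$, $u=U_j$ and $v=(K-1)a$, so that $v(1-q_y)\ge2a$ outside $B(y,1)$. Suppose that $y$ is not bad and that $B(y,3)$ contains no other saddle of $f$ with value within $a$ of $\ell$. We must show that $|T_y-u|\le v$. By \eqref{e:large}, each site $i\ne j$ meeting $B(y,2)$ lies in $B(y,3)$. By Lemma~\ref{l:local}, $\cP_i(f,t)$ is then constant for $|t-\ell|\le a$.

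Let $\tilde\chi$ be a cut-off equal to $0$ on $B(y,1)$ and to $1$ outside $B(y,2)$. Then
\[
\{f^{y,u+v}>u+v\}=\{f-u>v(1-q_y)\}\subset\{f-(\ell+a-u)\tilde\chi>u\}.
\]
For the last set, the partition of each site $i\ne j$ is $\cP_i(f,\ell+a)$, and site $j$ does not join its ends. By Lemma \ref{l:join}, the sides of $y$ are not connected in this set. Thus $T_y\le u+v$. (This is trivial if $u+v\ge\lambda_1$.)

In the other direction,
\[
\{f^{y,u-v}>u-v\}\supset\{f>u\}\cup\big(\{f>\ell-a\}\setminus B(y,1)\big).
\]
The set on the right realises all the connections of $\cP_i(f,\ell-a)$ for $i\ne j$, and it connects the sides of $y$ to the ends of $j$. So it connects the two sides, and $T_y\ge u-v$. (This is trivial if $u-v\le\lambda_2$.)
\end{proof}

\section{Graphs with random labels}\label{s:graph}

\begin{proof}[Proof (Lemma \ref{l:decouple})]
Let $b_e=\id_{U_e>t_e}$. It is non-increasing in $U_{e'}$ for $e'\ne e$, and unchanged when a constant is added to all labels. Convolve $\cR$ and the $b_e$ with a narrow Gaussian kernel, whose width we let tend to zero at the end. By (G3) the smoothed functions satisfy
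\[
|\partial_{e'}\partial_e\cR|\le\|\psi_s'\|_\infty(-\partial_{e'}b_e)\quad(e'\ne e),\qquad\sum_{e'}\partial_{e'}b_e=0 .
\]
Let $\Gamma^t=(1-t)\Gamma+t\tilde\Gamma$, and let $\E_t$ refer to labels with covariance $\sigma^2\Gamma^t$. By hypothesis $|\tilde\Gamma_{ee'}-\Gamma_{ee'}|\le4\eta(1-\Gamma^t_{ee'})$. Hence
\begin{align*}
\Big|\frac d{dt}\E_t\cR\Big|&=\frac{\sigma^2}2\Big|\sum_{e\ne e'}(\tilde\Gamma-\Gamma)_{ee'}\E_t\partial_e\partial_{e'}\cR\Big|
\le\frac{C\eta\sigma^2}s\sum_{e,e'}(1-\Gamma^t_{ee'})\E_t[-\partial_{e'}b_e]\\
&=\frac{C\eta\sigma^2}s\sum_{e,e'}\Gamma^t_{ee'}\E_t\partial_{e'}b_e=\frac{C\eta}s\sum_e\E_t[(U_e-\E U_e)b_e]\le\frac{Cn\eta\sigma}s ,
\end{align*}
where the last equality is Gaussian integration by parts.
\end{proof}

We deduce Lemma \ref{l:indep} from a bound on the blocks of a random minor. Call a block \emph{big} if it has at least three edges. Call labels \emph{admissible} if they are independent, take values in $[-1,1]$, and have densities $\pi_e$ with $\sup\pi_e\le2\inf\pi_e$.

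\begin{proposition}\label{p:blocks}
There are absolute constants $\epsilon_0\in(0,1)$ and $C$ with the following property. Let $G$ be a graph with $n$ edges and admissible labels, and let $\Psi(s)$ be the number of edges in big blocks of $G_s:=G_{[-s,s]}$. Then $\E\Psi(s)\le Cns^{2+\epsilon_0}$ for all $s\in(0,1]$.
\end{proposition}

\begin{proof}[Proof (Lemma \ref{l:indep})]
Let $\tau_0=\tau/(40\Lambda)$. On $J=[\ell-\tau_0,\ell+\tau_0]$ the density $\pi$ of each label varies by a factor at most $2$, and $|\pi^{(i)}|\le C_i\tau_0^{-i}\pi$. Condition on which labels lie above, in and below $J$, and rescale. By Proposition \ref{p:blocks}, the big blocks of $H_I$ contain at most $Cn(s/\tau_0)^{2+\epsilon_0}$ edges on average. Each of these edges contributes at most $\|\psi\|_\infty$ to $\cR$.

Now condition on which labels lie above, in and below $I$. Let $F_e$ be the conditional distribution function of a label in $I$, so that $F_e^{(i)}=O(s^{-1}\tau_0^{1-i})$ for $i\ge1$. A loop of $H_I$ contributes nothing. A bridge contributes $\int\psi_s\,dF_e$ on average. A block of two parallel edges contributes $\E\psi_s(\max(U_e,U_{e'}))=\int\psi_s\,d(F_eF_{e'})$. By the vanishing moments of $\psi$, both integrals are $O((s/\tau_0)^{k-1})$, and $k\ge4$.
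\end{proof}

It remains to prove Proposition \ref{p:blocks}. From here on $s$ is a free variable and constants are absolute. Note that $1/4\le\pi_e\le1$. At a level $|t|\le1/2$, edges are therefore open independently with probabilities $p_e\in[1/8,7/8]$. We write $\E_t$ for expectation at this level.

The \emph{volume} $\vol K$ of a cluster $K$ is the sum of the degrees in $G$ of its vertices. Let $o$ be a vertex chosen with probability proportional to its degree, and $K_o$ its cluster. For $N$ a power of two, let $P_N(t)$ be the probability that $N\le\vol K_o<2N$ at level $t$. Let $\varphi(x)=x\log(e/x)$ for $x\le1$ and $\varphi(x)=1$ for $x\ge1$. This function is non-decreasing, concave and subadditive, and $\varphi(x)\le2\sqrt x$.

A \emph{ghost set} $g$ of intensity $\lambda$ contains each vertex $v$ independently with probability $1-e^{-\lambda\deg v}$. Let $G/g$ be obtained by identifying the vertices of $g$. The cluster of $G/g$ containing $g$ is given infinite volume, and the other clusters are called \emph{white}. For a white cluster $K$, let $X(K)$ be the number of edges joining it to other clusters of $G/g$ of volume at least $\vol K$.

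\begin{lemma}\label{l:contact}
For $|t|\le1/2$,
\[
\E_t\sum_{K\ \mathrm{white},\ N\le\vol K<2N}X(K)^2\le Cn\,\varphi\big(e^{-\lambda N}P_N(t)\big).
\]
\end{lemma}

\begin{proof}
Let $g'$ be the union of $g$ and an independent ghost set of intensity $1/N$. Let $L$ be the union of the clusters of $G$ that meet $g'$, and let $X'(K)$ be the number of edges between $K$ and $L$. A cluster $K$ in the sum misses $g'$ with probability at least $e^{-2}$. Independently, each neighbour of at least the same volume meets $g'$ with probability at least $1-e^{-1}$. By Jensen's inequality, the left side is at most
\[
C\,\E_t\sum_{K\cap L=\emptyset,\ N\le\vol K<2N}X'(K)^2\le\frac{Cn}N\,\E_t[X'(K_o)^2;\mathcal A].
\]
Here $\mathcal A=\{o\notin L,\ N\le\vol K_o<2N\}$, so that $\P(\mathcal A)\le e^{-\lambda N}P_N(t)$.

Let $h$ be the sum of $\id_{e\text{ open}}-p_e$ over the edges touching $K_o$. Let $h'$ be the same sum over those that do not touch $L$. Exploring $K_o$ one edge at a time exhibits $h$ as the final value of a martingale with increments bounded by one. On $\mathcal A$ this takes fewer than $2N$ steps. The same is true of $h'$ conditionally on $L$, because the edges not touching $L$ are still independent with their original laws.

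Edges between $K_o$ and $L$ are closed, so $h'-h\ge X'(K_o)/8$ on $\mathcal A$. By Azuma's inequality, $\P(\mathcal A,\ X'(K_o)^2>v)\le4e^{-cv/N}$. Hence
\[
\E_t[X'(K_o)^2;\mathcal A]\le\int_0^\infty\min\big(\P(\mathcal A),4e^{-cv/N}\big)\,dv\le CN\varphi(\P(\mathcal A)).\qedhere
\]
\end{proof}

The point of the next lemma is that the scale may depend on the graph, but lies in a fixed range.

\begin{lemma}\label{l:scale}
There is an absolute constant $s_0>0$ such that, for every $G$ with admissible labels, $\E\Psi(s)\le ns^2/2$ for some $s\in[s_0,1/2]$.
\end{lemma}

\begin{proof}
Let $M$ be a large constant and $s\le M^{-2}$. Take a ghost set $g$ of intensity $\lambda=s^2/M$. Let $t_e^g\ge t_e$ be the analogue of $t_e$ in $G/g$. Neither depends on $U_e$.

\emph{Step 1: the effect of the ghost.} The ranks of $G$ and $G/g$ are $\sum_e\id_{U_e>t_e}$ and $\sum_e\id_{U_e>t_e^g}$. They differ by at most $|g|$, and $\E|g|\le2\lambda n$. Since $U_e\in(a,2a)$ with probability at least $a/4$,
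\begin{equation}\label{e:ghost}
\sum_e\P(t_e\le a,\ t_e^g>2a)\le8\lambda n/a\le8ns/M\qquad(a=s,2s).
\end{equation}

\emph{Step 2: the law of $t_e^g$.} If $t_e^g$ is finite, it is the label of a unique edge $e'$. At level $t_e^g$, with $e$ and $e'$ closed, both of them join the same two clusters of $G/g$. Let $K_e$ be the smaller of these, which is white. Integrate over $U_{e'}=t$ and note that closing two given edges has probability at least $1/64$. Lemma~\ref{l:contact} gives
\begin{equation}\label{e:sizes}
\sum_e\P(|t_e^g|\le4s,\ N\le\vol K_e<2N)\le Cns\,\varphi_N,\qquad\varphi_N:=\sup_{|t|\le4s}\varphi\big(e^{-\lambda N}P_N(t)\big).
\end{equation}
We have $\varphi_N\le1$ and $\sum_{N>M^2s^{-2}}\varphi_N\le C/M$. With \eqref{e:ghost}, this yields
\begin{equation}\label{e:crude}
\sum_e\P(|t_e|\le2s)\le Cns\log(1/s).
\end{equation}

\emph{Step 3: small clusters.} Let $\mathcal B_e$ be the event that $e$ lies in a big block of $G_s$ when $U_e$ is reset to $0$. Then $\E\Psi(s)\le2s\sum_e\P(\mathcal B_e)$, and $|t_e|\le s$ on $\mathcal B_e$. Put $N_0=\lceil s^{-1/4}\rceil$. We claim that
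\begin{equation}\label{e:small}
\P(\mathcal B_e,\ |t_e^g|\le2s,\ \vol K_e<N_0)\le C(sN_0)^2+CsN_0\,\P(|t_e|\le2s).
\end{equation}

Let $x$ be the end of $e$ in $K_e$; we sum over the two possibilities. Run invasion percolation from $x$ in $G\setminus e$. That is, reveal one at a time the labels of the edges at each new vertex, and then cross the boundary edge with the highest label. Let $\mathcal E$ be the set of the first $N_0$ edges revealed. The invasion exhausts $K_e$ before leaving it, so $\mathcal E$ contains every edge other than $e$ that touches $K_e$, including $e'$. The probability that two edges of $\mathcal E$ have labels in $[-2s,2s]$ is at most $(4sN_0)^2$.

Suppose that $e'$ is the only one, and set $U_e=0$. Then $K_e$ is a vertex of $G_{2s}$ incident only to $e$ and $e'$. Since $G_s$ is a minor of $G_{2s}$, the edge $e$ lies in a big block of $G_{2s}$. So $e$ and $e'$ are not parallel, and after contracting $e'$ the edge $e$ is neither a loop nor a bridge. In other words, $|t_e|\le2s$ once $U_{e'}$ is raised above $2s$.

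For a fixed edge $e'$, neither this last event nor $\{e'\in\mathcal E\}$ depends on $U_{e'}$. Also $\P(|U_{e'}|\le2s)\le32s\,\P(U_{e'}>2s)$. The probability of the present case is therefore at most $32s\sum_{e'}\P(e'\in\mathcal E,\ |t_e|\le2s)$. This proves \eqref{e:small}.

Combining \eqref{e:ghost}--\eqref{e:small}, we obtain
\begin{equation}\label{e:psi}
\E\Psi(s)\le Cns^2\Big(\frac1M+s^{1/2}+\sum_{N_0/2\le N\le M^2s^{-2}}\varphi_N\Big).
\end{equation}

\emph{Step 4: choice of the scale.} The event defining $P_N$ is decided by the first $2N$ steps of the exploration of $K_o$. The likelihood ratio of these steps between the levels $t$ and $0$ has second moment at most $(1+Ct^2)^{2N}$. By the Cauchy--Schwarz inequality, for $|t|\le4s$ and $N\le M^2s^{-2}$,
\[
P_N(t)\le P_N(0)+C_M\big(P_N(0)Ns^2\big)^{1/2},\qquad\text{so}\qquad\varphi_N\le\varphi(P_N(0))+C_M\big(P_N(0)Ns^2\big)^{1/4}.
\]
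Take $s=s_i=2^{-13^i}$, and let $Q_i$ be the probability that $s_i^{-1/4}/2\le\vol K_o<2s_i^{-3}$ at level $0$. These ranges of volumes are disjoint for $i\ge1$, so $\sum_iQ_i\le1$. The sum in \eqref{e:psi} has at most $C13^i$ terms. By concavity of $\varphi$, it is at most $CiQ_i+C_MQ_i^{1/4}$.

First fix $M$ so that the first term of \eqref{e:psi} is at most $ns^2/6$. Next fix $i_0$ so that $s_{i_0}\le M^{-2}$ and the second term is at most $ns^2/6$ for $i\ge i_0$. Since $\sum1/i$ diverges, for every $\eta>0$ there is $i_1$, depending only on $i_0$ and $\eta$, such that $iQ_i\le\eta$ for some $i\in[i_0,i_1]$. For small $\eta$ the third term is then also at most $ns^2/6$. The lemma follows with $s_0=s_{i_1}$.
\end{proof}

\begin{proof}[Proof (Proposition \ref{p:blocks})]
Define $\epsilon_0$ by $s_0^{\epsilon_0}=1/2$. We prove that $\E\Psi(t)\le s_0^{-3}nt^{2+\epsilon_0}$ for all graphs and admissible labels, by induction on $\lceil\log_2(1/t)\rceil$. The bound is trivial for $t\ge s_0$.

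Let $t<s_0$ and take $s$ from Lemma \ref{l:scale}. Condition on which labels lie above, in and below $[-s,s]$, and let $G'$ be the union of the big blocks of $G_s$. Its labels, divided by $s$, are admissible. Every big block of $G_t$ is a big block of the corresponding minor of $G'$. By the induction hypothesis,
\[
\E\Psi(t)\le s_0^{-3}(t/s)^{2+\epsilon_0}\,\E\Psi(s)\le s_0^{-3}nt^{2+\epsilon_0}\cdot\tfrac12s^{-\epsilon_0}\le s_0^{-3}nt^{2+\epsilon_0}.\qedhere
\]
\end{proof}

\end{document}
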